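\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\SU}{{\rm SU}}
\newcommand{\Mp}{{\rm Mp}}
\newcommand{\Ind}{{\rm Ind}}
\newcommand{\FJ}{{\rm FJ}}
\newcommand{\RS}{{\rm RS}}
\newcommand{\disc}{{\rm disc}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bs}{\backslash}

\title[On the cubic algebras occurring in cusp forms on $G_2$]
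{On the cubic algebras occurring in the Fourier expansions of cusp forms on $G_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fourier coefficients of automorphic forms on the split group $G_2$ over a number field are indexed by cubic algebras.
Using degenerate Whittaker functionals and Fourier--Jacobi coefficients, we classify the cuspidal representations
for which few algebras occur. If only finitely many \'etale algebras occur, then exactly one does, and the
representation has a cubic unipotent parameter. No cubic field occurs if and only if the representation
is of Rallis--Schiffmann type. In every other case infinitely many non-Galois cubic fields occur,
with arbitrarily prescribed completions at finitely many places outside a set of density zero.
Over $\Q$, the number of these fields grows at least like a power of the discriminant bound.
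\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

An automorphic form whose Fourier expansion involves only a few orbits of characters is expected to come from a
smaller group. The classical example is a cusp form of half-integral weight whose non-zero coefficients lie in
finitely many square classes. By a theorem of Vign\'eras \cite{Vi}, it is a linear combination of unary theta series.
Gelbart and Piatetski-Shapiro \cite{GPS} gave the representation theoretic version, and Li \cite{Li} treated
such distinguished cusp forms on symplectic groups of higher rank.

In this paper we solve the corresponding problem for the split exceptional group $G$ of type $G_2$.

Let $F$ be a number field, $\A$ its ring of adeles, and $\psi$ a non-trivial character of $F\bs\A$.
Let $P=MN$ be the Heisenberg parabolic subgroup of $G$. The characters $\psi_f$ of $N(F)\bs N(\A)$ are indexed by binary
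cubic forms $f$, and the non-degenerate $M(F)$-orbits correspond to the \'etale cubic $F$-algebras $E_f$
(see \cite{GGS} and Section \ref{pre}). For an automorphic form $\varphi$, put
$$\varphi_f(g)=\int_{N(F)\bs N(\A)}\varphi(ng)\overline{\psi_f(n)}\,dn .$$
Let $\pi\simeq\otimes'_v\pi_v$ be an irreducible subspace of the cusp forms on $G(\A)$. We study the set of isomorphism classes
$$\Xi(\pi)=\{E_f\ |\ \disc(f)\neq0,\ \varphi_f\neq0\text{ for some }\varphi\in\pi\}.$$
For a finite place $v$, let $\Xi(\pi_v)$ be the set of \'etale cubic $F_v$-algebras $E_f$ such that
${\rm Hom}_{N(F_v)}(\pi_v,\psi_f)\neq0$.

Gan proved that $\Xi(\pi)$ is never empty \cite[Theorem 3.1]{Ga}. Two families are known for which it is small.
For the cubic unipotent representations of Gan, Gurevich and Jiang \cite{GGJ}, it has one element.
For the Rallis--Schiffmann lifts from the metaplectic group $\Mp_2$ (\cite{RS}, \cite{GG}), it contains no field.
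Gurevich and Segal \cite{GuS} characterized the second family by a pole at $s=2$ of the standard $L$-function $L^S(s,\pi)$
of degree seven. They also studied $\Xi(\pi)$ under the assumption that this pole exists.
As far as we know, it has remained open whether these are the only ways in which $\Xi(\pi)$ can be finite or contain no field.
We show that they are. The starting point is that local conditions can be imposed independently.

\begin{theorem}\label{WA}
Let $S$ be a non-empty finite set of finite places. The image of the map $E\mapsto(E\otimes_FF_v)_{v\in S}$ on $\Xi(\pi)$ is
$\prod_{v\in S}\Xi(\pi_v)$.
\end{theorem}

For an \'etale cubic algebra $E$, let $V_E$ be the two-dimensional Artin representation with $\zeta_E(s)=\zeta(s)L(s,V_E)$,
where $\zeta=\zeta_F$. Identities between partial $L$-functions are understood factor by factor, for $S$ sufficiently large.

\begin{theorem}\label{main}
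Exactly one of the following holds.
\begin{enumerate}[{\rm (I)}]
\item $\Xi(\pi)$ consists of a single algebra $E$, and
\begin{equation}\label{LI}
L^S(s,\pi)=L^S(s-1,V_E)L^S(s,V_E)L^S(s+1,V_E)L^S(s,\det V_E).
\end{equation}
\item $\Xi(\pi)$ is infinite and contains no field, and there is a cuspidal representation $\tau$ of $\PGL_2(\A)$ with
\begin{equation}\label{LII}
L^S(s,\pi)=\zeta^S(s-1)\zeta^S(s)\zeta^S(s+1)L^S(s-\tfrac12,\tau)L^S(s+\tfrac12,\tau).
\end{equation}
\item For every finite set $S$ of finite places, each element of $\prod_{v\in S}\Xi(\pi_v)$ comes from infinitely many
non-Galois cubic fields in $\Xi(\pi)$. For all $v$ outside a set of density zero, $\Xi(\pi_v)$ contains every \'etale cubic $F_v$-algebra.
\end{enumerate}
Conversely, \eqref{LI} implies {\rm (I)} and \eqref{LII} implies {\rm (II)}.
\end{theorem}

\begin{remark}
The identity \eqref{LI} says that $\pi$ is nearly equivalent to the members of the cubic unipotent Arthur packet attached to $E$.
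If $E$ is not a field, then \cite[Theorem 16.1]{GG} shows further that $\pi$ is contained in the Rallis--Schiffmann lift of a space of
elementary theta functions. If $E$ is a field, we do not determine the components of $\pi$ at the finitely many remaining places.
\end{remark}

Let $\RS_\psi(\pi)$ be the theta lift of $\pi$ to $\Mp_2(\A)$ (see Section \ref{known}). Let $c_v$ be the Satake parameter
of $\pi_v$, viewed in $\GL_7(\C)$, and let $q_v$ be the order of the residue field.

\begin{corollary}\label{RScor}
The set of places $v$ at which $q_v$ is an eigenvalue of $c_v$ has a density $d(\pi)\in\{0,\frac13,\frac23,1\}$.
The following are equivalent:
\begin{enumerate}
\item $\Xi(\pi)$ contains no field;
\item $\Xi(\pi_v)$ contains no field for any finite place $v$;
\item $d(\pi)>\frac23$;
\item $L^S(s,\pi)$ has a pole at $s=2$;
\item $\RS_\psi(\pi)\neq0$.
\end{enumerate}
\end{corollary}

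The implications $(5)\Leftrightarrow(4)\Rightarrow(1),(3)$ are in \cite{GuS}. The new assertion is that each of (1), (2), (3) is sufficient.

Over $\Q$ we have a quantitative version.

\begin{theorem}\label{count}
Let $F=\Q$. There is an absolute constant $\delta>0$ such that, in cases {\rm (II)} and {\rm (III)},
$$\#\{E\in\Xi(\pi)\ |\ |\disc(E)|\le X\}\gg_\pi X^\delta\qquad(X\to\infty).$$
In case {\rm (III)} this remains true if only non-Galois fields are counted.
\end{theorem}

\begin{corollary}\label{QMF}
Let $F=\Q$. A cuspidal quaternionic modular form of weight $l\ge3$ and any level is zero if all its Fourier coefficients
attached to cubic fields vanish identically on $G(\A)$.
\end{corollary}

In level one, this means that a cusp form is determined by its coefficients at orders in totally real cubic fields.

The proof of Theorem \ref{WA} adapts the argument by which Howe \cite{Ho} compared the local and global ranks of automorphic forms.
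That argument needs an abelian unipotent radical, whereas the coefficients $\varphi_f$ only recover the constant term of $\varphi$ along the center of $N$.
We therefore first expand along the center of the unipotent radical of the other maximal parabolic subgroup $Q$,
as in \cite[Section 8]{GGS} and \cite[Section 4]{KY}. We then construct local vectors all of whose $Q$-translates see a single cubic algebra.
When no field occurs, this determines the Satake parameters up to one unknown number at each place.
We control these numbers by Fourier--Jacobi descent to $\Mp_2$. The formalism is that of \cite{Ik}, and it has been used on $G_2$ in
\cite{GG}, \cite{GuS} and \cite{KY}.

The paper is arranged as follows. Section \ref{pre} fixes the notation for the two maximal parabolic subgroups and the Jacobi group.
Section \ref{known} states the results we need on the known lifts. In Section \ref{DWF} we compute the twisted Jacquet modules of unramified representations.
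Sections \ref{FE} and \ref{FJ} treat the Fourier and the Fourier--Jacobi expansions, first locally and then globally.
Theorems \ref{WA} and \ref{main} and Corollary \ref{RScor} are proved in Section \ref{proof}.
The last two sections prove Theorem \ref{count} and Corollary \ref{QMF}.

\section{Preliminaries}\label{pre}

We regard $G$ as a Chevalley group with Borel subgroup $B=TU_B$, short simple root $\alpha$, long simple root $\beta$, and
root subgroups $X_\gamma=\{x_\gamma(r)\}$. We will use the following pairings:
\begin{equation}\label{table}
\begin{array}{c|cccccc}
\gamma&\alpha&\beta&\alpha+\beta&2\alpha+\beta&3\alpha+\beta&3\alpha+2\beta\\ \hline
\langle\gamma,\alpha^\vee\rangle&2&-3&-1&1&3&0\\
\langle\gamma,\beta^\vee\rangle&-1&2&1&0&-1&1
\end{array}
\end{equation}
The non-zero weights of the seven-dimensional representation of the dual group are the coroots of the long roots, namely
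$\pm\beta^\vee$, $\pm(\alpha^\vee+\beta^\vee)$ and $\pm(\alpha^\vee+2\beta^\vee)$. A semisimple class of the dual group is determined by its eigenvalues in this representation.

We write $[H]=H(F)\bs H(\A)$. If $g$ normalizes a group $H$ with a character $\chi$, put $\chi^g(h)=\chi(ghg^{-1})$.
A linear form $\Lambda$ is an $(H,\chi)$-functional if $\Lambda(h\xi)=\chi(h)\Lambda(\xi)$. In that case $\Lambda\circ g$ is an $(H,\chi^g)$-functional.

\subsection{The Heisenberg parabolic subgroup $P=MN$}
The Levi subgroup $M\simeq\GL_2$ has roots $\pm\alpha$ and determinant $3\alpha+2\beta$.
The center of $N$ is $Z=X_{3\alpha+2\beta}$, and $N/Z$ is abelian. To a form
$f=(a,b,c,d)=ax^3+bx^2y+cxy^2+dy^3$ we attach the character
$$\psi_f\big(x_{3\alpha+\beta}(r_0)x_{2\alpha+\beta}(r_1)x_{\alpha+\beta}(r_2)x_\beta(r_3)z\big)=\psi(ar_0+br_1+cr_2+dr_3),\quad z\in Z.$$
With a suitable normalization of the $x_\gamma$, the group $M$ acts on the forms by linear substitutions twisted by $\det^{-1}$.
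If $\disc(f)\ne0$, let $E_f$ be the coordinate ring of the zero scheme of $f$ in $\PP^1$. Over a field of characteristic zero,
$f\mapsto E_f$ identifies the non-degenerate orbits with the isomorphism classes of \'etale cubic algebras \cite[Sections 3 and 4]{GGS}.
Over a local field these orbits are open. We call $f$ monic if $a=1$. Every non-degenerate orbit contains a monic form.

\subsection{The parabolic subgroup $Q=LU$ and the Jacobi group}\label{Q}
The Levi subgroup $L\simeq\GL_2$ has roots $\pm\beta$ and determinant $2\alpha+\beta$, and $\delta_Q=|\det|^5$. The center of $U$ is
$$C=X_{3\alpha+\beta}Z\subset N.$$
For all monic $f$, the character $\psi_f$ has the same restriction to $C$, which we denote by $\chi_1$.
The group $L$ acts transitively on the non-trivial characters of $C$.
An element of $Q$ fixing $\chi_1$ normalizes $Z$, and hence lies in $B$.

The quotient $U/C$ is a three-dimensional Heisenberg group with center $X_{2\alpha+\beta}$. Identify the derived group of $L$ with $\SL_2$, and
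let $J=U\rtimes\SL_2$ be the Jacobi group. It contains $N$.
Let $\omega$ be the Weil representation of $(U/C)\rtimes\Mp_2$ with central character $\psi$, realized on Schwartz functions $\phi$ in one variable.
Put
$$f_r=(0,1,0,r)=y(x^2+ry^2).$$
Locally and globally, we have
\begin{equation}\label{weil}
(\omega(x_\alpha(t))\phi)(0)=\phi(t),\qquad (\omega(n)\phi)(0)=\psi_{f_0}(n)\phi(0)\quad(n\in N).
\end{equation}
If $u$ is a square in a local field, the standard lift of $\beta^\vee(u)$ multiplies $\phi(0)$ by $|u|^{1/2}$.
This holds for the Weil representation attached to any additive character.

\section{Cusp forms on $G$ and the known lifts}\label{known}

We take $\pi$ to be the space of smooth vectors in an irreducible closed subspace of $L^2_{\rm cusp}([G])$.
Its elements are bounded and rapidly decreasing. In particular, for every $m>0$,
\begin{equation}\label{decay}
\varphi(u\beta^\vee(t)g)=O(|t|^{-m}),\qquad u\in U_B(\A),\ t\in\A^\times,\ |t|\ge1,
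\end{equation}
uniformly for $g$ in a compact set. Indeed, ${\rm Ad}(u\beta^\vee(t))^{-1}$ multiplies a rational highest root vector by $t^{-1}$,
so the height of this point in $[G]$ is at least a positive power of $|t|$.

On $[G]$ and on $[\Mp_2]$, the identical vanishing of a given Fourier coefficient defines a closed invariant subspace of $L^2$,
because it means orthogonality to a family of compactly supported Poincar\'e series.

\subsection{Rallis--Schiffmann lifts}
We first recall Waldspurger's description of the genuine cuspidal spectrum of $\Mp_2(\A)$ (\cite{Wa1}, \cite{Wa2}). It is a Hilbert direct sum
\begin{equation}\label{wald}
\mathcal{A}_{00}\oplus\bigoplus_{r\in F^\times/F^{\times2}}\Theta_r .
\end{equation}
The space $\Theta_r$ is spanned by cuspidal elementary theta functions, whose Fourier coefficients are supported on $rF^{\times2}$.
Each of its irreducible constituents is, at almost all places, the even Weil representation attached to $x\mapsto\psi_v(rx)$.
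Each irreducible constituent of $\mathcal{A}_{00}$ is, at almost all places, an irreducible unramified principal series whose parameters $z_v'^{\pm1}$ are the
Satake parameters of a cuspidal representation of $\PGL_2(\A)$. By \cite{GJ},
\begin{equation}\label{GJ}
q_v^{-1/4}\le|z'_v|\le q_v^{1/4}.
\end{equation}

Restricting the theta kernel of $\Mp_2\times{\rm SO}_7$ to $\Mp_2\times G$ gives lifts in both directions.
The lift to $G$ is the Rallis--Schiffmann lift, and $\RS_\psi(\pi)$ is the lift of $\pi$ to $\Mp_2$.

\begin{theorem}[{\cite[Sections 1 and 2]{GuS}, building on \cite{RS} and \cite{GG}}]\label{GuS}
The following are equivalent:
\begin{enumerate}
\item $L^S(s,\pi)$ has a pole at $s=2$;
\item $\RS_\psi(\pi)\ne0$;
\item $\pi$ has a non-zero period over the subgroup $\SU_3^K\subset G$, a form of $\SL_3$, for some \'etale quadratic algebra $K$;
\item $\pi$ is nearly equivalent to a summand of the Rallis--Schiffmann lift of a square-integrable automorphic representation of $\Mp_2(\A)$.
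\end{enumerate}
In this case, either \eqref{LII} holds for some cuspidal $\tau$, or \eqref{LI} holds for some $E$ which is not a field.
\end{theorem}

\subsection{Cubic unipotent representations}
Let $k$ be a $p$-adic field whose residue field has order $q$, and let $E$ be one of the three unramified \'etale cubic $k$-algebras.
The eigenvalues $(\eta_1,\eta_2)$ of Frobenius on $V_E$ are $(1,1)$, $(1,-1)$, or the two primitive cube roots of unity.
Let $\sigma_E$ be the irreducible unramified representation of $G(k)$ whose Satake parameter has the eigenvalues
\begin{equation}\label{satE}
\eta_1q,\ \eta_2q,\ \eta_1,\ \eta_2,\ \eta_1q^{-1},\ \eta_2q^{-1},\ \eta_1\eta_2 .
\end{equation}
We need the following fact only for $p>3$.

\begin{prop}[\cite{HMS}, \cite{GGJ}]\label{unip}
Assume $p>3$. Then $\Xi(\sigma_E)=\{E\}$.
\end{prop}

The reason is that $\sigma_E$ occurs in the restriction to $G(k)$ of the minimal representation of the quasi-split group ${\rm Spin}_8^E$.
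The non-trivial characters of $N(k)$ which occur in that representation correspond to multiples of the forms $N_{E/k}(ux+u'y)$ with $u,u'\in E$.

\section{Degenerate Whittaker functionals}\label{DWF}

In this section $k$ is a $p$-adic field with ring of integers $\mathcal{O}$ and uniformizer $\varpi$. We identify groups with their $k$-points.
For a smooth representation $V$ of $G$, let $V_f$ be its twisted Jacquet module with respect to $(N,\psi_f)$.
The functor $V\mapsto V_f$ is exact, and $\Xi(V)$ is the set of \'etale $E_f$ with $V_f\ne0$.

\subsection{Degenerate principal series}
For an unramified character $\mu$ of $k^\times$, let $I_P(\mu)$ and $I_Q(\mu)$ be the representations obtained from $\mu\circ\det$ by normalized induction.
Put $z=\mu(\varpi)$. By \eqref{table}, the Satake parameters of their unramified constituents have the eigenvalues
\begin{align}
I_P(\mu):&\quad z^{\pm1}q^{1/2},\ z^{\pm1}q^{-1/2},\ z^2,\ 1,\ z^{-2};\label{satP}\\
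I_Q(\mu):&\quad z^{\pm1}q^{1/2},\ z^{\pm1}q^{-1/2},\ q,\ 1,\ q^{-1}.\label{satQ}
\end{align}

\begin{lemma}\label{bigcell}
Let $V$ be induced from an unramified character of $R\in\{B,P,Q\}$. Let $f=(a,b,c,d)$, and assume $d=0$ if $R=Q$. Then $V_f\ne0$.
If $\psi_f$ is trivial on $N(\mathcal{O})$, then some Iwahori-fixed vector has non-zero image in $V_f$.
\end{lemma}

\begin{proof}
Let $w_0$ be the longest Weyl element. The functions supported on $Rw_0U_B$ form a $U_B$-submodule $C_c^\infty(X_R\bs U_B)$,
where $X_R$ is $1$, $X_\alpha$ or $X_\beta$ respectively. By assumption, $\psi_f$ is trivial on $X_R\cap N$.
Integration against $\overline{\psi_f}$ over the closed subset $(X_R\cap N)\bs N$ is therefore a non-zero $(N,\psi_f)$-functional on this submodule.
If $\psi_f$ is trivial on $N(\mathcal{O})$, it does not vanish on the Iwahori-fixed vector supported on $Rw_0U_B(\mathcal{O})$.
Both claims now follow from exactness.
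\end{proof}

\begin{lemma}\label{IQ}
\begin{enumerate}
\item If $\disc(f)\neq0$, then $\dim I_Q(\mu)_f$ is the number of zeros of $f$ in $\PP^1(k)$. In particular, $\Xi(I_Q(\mu))$ is the set of \'etale cubic algebras which are not fields.
\item For $f_0=x^2y$, the space $I_Q(\mu)_{f_0}$ has dimension three, and $\beta^\vee(u)$ acts on it with the eigenvalues
$$\mu(u)|u|^{3/2},\qquad\mu(u)^{-1}|u|^{3/2},\qquad|u|.$$
\end{enumerate}
\end{lemma}

\begin{proof}
For each short root $\lambda$, let $e_\lambda$ be a vector of weight $\lambda$ in the seven-dimensional representation of $G$.
The stabilizer of the line $[e_{2\alpha+\beta}]$ is $Q$. We may thus realize $I_Q(\mu)$ on the locally constant functions $\Phi$ on the cone
$Ge_{2\alpha+\beta}$ which satisfy $\Phi(te)=\mu(t)^{-1}|t|^{-5/2}\Phi(e)$, with $(g\Phi)(e)=\Phi(g^{-1}e)$.

By the Bruhat decomposition, $P$ has three orbits on $G/Q$, represented by the lines $[e_\lambda]$ in the table below.
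The stabilizer $N_\lambda$ of $[e_\lambda]$ in $N$ is the product of the $X_\gamma\subset N$ with $\langle\lambda,\gamma^\vee\rangle\ge0$.
$$\begin{array}{c|ccc}
\lambda&-\alpha-\beta&\alpha&2\alpha+\beta\\ \hline
N_\lambda&X_{3\alpha+\beta}&X_{2\alpha+\beta}X_{3\alpha+\beta}Z&N\\
\psi_f|_{N_\lambda}=1&a=0&a=b=0&f=0
\end{array}$$
Each orbit maps onto $P/B=\PP^1(k)$, and the fibers are the $N$-orbits.
The orbits give a filtration of $I_Q(\mu)$. The twisted Jacquet module of each graded piece is the space of sections of a sheaf on $\PP^1(k)$,
whose stalks are the twisted Jacquet modules of the fibers (see \cite{BZ}).
Such a stalk has dimension one if $\psi_f$ is trivial on the stabilizer in $N$ of a point of the fiber, and is zero otherwise.

Let $f\neq0$. By the table and $M$-equivariance, the first orbit contributes one dimension for each zero of $f$ in $\PP^1(k)$.
The second contributes one for each multiple zero, and the third contributes nothing. This proves (1).

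The form $f_0$ has a simple zero at $(1:0)$ and a double zero at $(0:1)$. The contributing fibers are therefore $N[e_\lambda]$ for
$\lambda=-\alpha-\beta$, $-2\alpha-\beta$ and $-\alpha$. The corresponding functional on the graded piece is
$\Phi\mapsto\int_{N/N_\lambda}\Phi(ne_\lambda)\psi_{f_0}(n)\,dn$.
The element $\beta^\vee(u)$ fixes $\psi_{f_0}$. By a change of variables, it multiplies this functional by
$$\big(\mu(u)|u|^{5/2}\big)^{i}\,|u|^{j},\qquad i=\langle\lambda,\beta^\vee\rangle,\quad
j=\sum_{X_\gamma\subset N,\ X_\gamma\not\subset N_\lambda}\langle\gamma,\beta^\vee\rangle .$$
In the three cases $N_\lambda$ is $X_{3\alpha+\beta}$, $X_\beta$ and $X_\beta X_{\alpha+\beta}Z$.
By \eqref{table}, $(i,j)$ is $(-1,4)$, $(0,1)$ and $(1,-1)$ respectively. This proves (2).
\end{proof}

\subsection{Unramified representations}
We recall the reducibility points found by Mui\'c \cite{Mu}; see also \cite[Section 3]{GaS}.
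An unramified principal series $\Ind_B^G\chi$ is reducible only if $\chi\circ\gamma^\vee=|\cdot|^{\pm1}$ for some root $\gamma$.
The representation $I_P(\mu)$ is reducible only if $z=q^{\pm3/2}$, or $z=\eta q^{\pm1/2}$ with $\eta^2=1$ or $\eta^3=1$.
The representation $I_Q(\mu)$ is reducible only if $z=q^{\pm5/2}$ or $z^2=q^{\pm1}$.

\begin{prop}\label{unram}
Assume $p>3$. Let $V$ be an irreducible unramified representation of $G$ with $\Xi(V)\neq\emptyset$. Then exactly one of the following holds:
\begin{enumerate}[{\rm (a)}]
\item $V$ is an irreducible representation $\Ind_B^G\chi$ or $I_P(\mu)$, and $\Xi(V)$ contains every \'etale cubic algebra;
\item $V$ is an irreducible representation $I_Q(\mu)$, and $\Xi(V)$ consists of the \'etale cubic algebras which are not fields;
\item $V=\sigma_E$ for an unramified $E$, and $\Xi(V)=\{E\}$.
\end{enumerate}
Further, the following are equivalent: $\Xi(V)$ contains no field; $V$ is a constituent of some $I_Q(\mu)$; $q$ is an eigenvalue of the Satake parameter of $V$.
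If $V$ is a constituent of $I_Q(\mu)$ with $z^2=q^{\pm1}$, then {\rm (c)} holds.
\end{prop}

\begin{proof}
Write $V$ as the unramified constituent of $\Ind_B^G\chi$. If the latter is reducible, we may conjugate $\chi$ by the Weyl group so that
$\chi\circ\gamma^\vee=|\cdot|^{-1}$ with $\gamma=\alpha$ or $\beta$. Then $V$ is the unramified constituent of some $I_P(\mu)$ or $I_Q(\mu)$.
If this is reducible too, we insert the above values of $z$ in \eqref{satP} and \eqref{satQ} and compare with \eqref{satE}.
We find that $V$ is trivial for $z=q^{\pm3/2}$ and $z=q^{\pm5/2}$ respectively, and that $V$ is some $\sigma_E$ for the other values.
The trivial representation is excluded by $\Xi(V)\neq\emptyset$. The descriptions of $\Xi(V)$ follow from Lemmas \ref{bigcell} and \ref{IQ} and Proposition \ref{unip}.
This also proves the last assertion.

If $q$ is an eigenvalue, then $\chi\circ\gamma^\vee=|\cdot|^{-1}$ for a long root $\gamma$, so $V$ is a constituent of some $I_Q(\mu)$.
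Then $\Xi(V)$ contains no field, by Lemma \ref{IQ}. Finally, if $\Xi(V)$ contains no field, then we are in case (b), or in case (c) with $E$ not a field.
In both cases $q$ is an eigenvalue, by \eqref{satQ} and \eqref{satE}.
\end{proof}

\section{Fourier expansion along the center of $U$}\label{FE}

\subsection{The non-archimedean case}
We keep the notation of Section \ref{DWF}.

\begin{lemma}\label{test}
Let $V$ be a smooth representation of $G$ and let $E\in\Xi(V)$. There is a non-zero vector $\xi\in V$ such that, for every $h\in Q$:
\begin{enumerate}
\item every $C$-invariant functional vanishes on $h\xi$;
\item if $f$ is monic and some $(N,\psi_f)$-functional does not vanish on $h\xi$, then $\disc(f)\ne0$ and $E_f\simeq E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Omega$ be the open $M$-orbit of forms corresponding to $E$, and fix a monic $f^*\in\Omega$.
Choose an $(N,\psi_{f^*})$-functional $\Lambda^*$ and a vector $\xi_0$ with $\Lambda^*(\xi_0)=1$.
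Take a compact open subgroup $N_0\subset N$ so large that $f\in\Omega$ whenever $\psi_f=\psi_{f^*}$ on $N_0$, and put
$$\xi_1=\frac1{\vol(N_0)}\int_{N_0}\overline{\psi_{f^*}(n)}\,n\xi_0\,dn .$$
Then $\Lambda^*(\xi_1)=1$, and every $(N,\psi_f)$-functional with $f\notin\Omega$ vanishes on $\xi_1$.

Let $Q_0\subset Q$ be a compact open subgroup fixing $\xi_1$. The orbit $\chi_1^{Q_0}$ is an open set of non-trivial characters of $C$.
Take a compact open subgroup $C_0\subset C$ so large that every character which agrees with $\chi_1$ on $C_0$ lies in this orbit. Put
$$\xi=\frac1{\vol(C_0)}\int_{C_0}\overline{\chi_1(c)}\,c\xi_1\,dc .$$
Then $\Lambda^*(\xi)=1$, so $\xi\neq0$. If $\Lambda$ is a $(C,\chi)$-functional and $h\in Q$, then
$$\Lambda(h\xi)=\begin{cases}\Lambda(h\xi_1)&\text{if $\chi^h=\chi_1$ on $C_0$,}\\0&\text{otherwise.}\end{cases}$$
Taking $\chi=1$ gives (1).

Now let $f$ be monic and let $\Lambda$ be an $(N,\psi_f)$-functional with $\Lambda(h\xi)\ne0$. Then $\chi_1^h=\chi_1^\kappa$ for some $\kappa\in Q_0$.
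The element $h'=h\kappa^{-1}$ fixes $\chi_1$, so it lies in $B\subset P$. We obtain
$$0\neq\Lambda(h\xi)=\Lambda(h\xi_1)=\Lambda(h'\xi_1).$$
Since $\Lambda\circ h'$ is an $(N,\psi_f^{h'})$-functional, the form corresponding to $\psi_f^{h'}$ lies in $\Omega$.
As $\Omega$ is stable under $P$, we conclude that $f\in\Omega$.
\end{proof}

We say that such a vector $\xi$ is \emph{adapted to $E$}.

\subsection{The global case}
For a character $\chi$ of $[C]$, let $\varphi_{C,\chi}$ be the corresponding Fourier coefficient of $\varphi$.
For $\gamma\in L(F)$ we have $\varphi_{C,\chi_1^\gamma}(g)=\varphi_{C,\chi_1}(\gamma g)$.
The function $n\mapsto\varphi_{C,\chi_1}(ng)$ is a smooth function on the compact abelian group $[N/Z]$, and only monic forms occur in its expansion. Hence
\begin{equation}\label{expansion}
\varphi(g)=\varphi_{C,1}(g)+\sum_{\gamma}\varphi_{C,\chi_1}(\gamma g),\qquad
\varphi_{C,\chi_1}(g)=\sum_{f\ {\rm monic}}\varphi_f(g),
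\end{equation}
where $\gamma$ runs over $L(F)$ modulo the stabilizer of $\chi_1$ on the left. Let $\A^S$ be the ring of adeles away from $S$.

\begin{prop}\label{global}
Let $S$ be a non-empty finite set of finite places. For $v\in S$, let $\xi_v\in\pi_v$ be adapted to $E_v\in\Xi(\pi_v)$. Let
$\varphi=(\otimes_{v\in S}\xi_v)\otimes\xi^S\in\pi$ and $g\in G(\A^S)$. Then $\varphi_{C,1}(g)=0$.
If $\gamma\in L(F)$, $f$ is monic and $\varphi_f(\gamma g)\ne0$, then $\disc(f)\ne0$ and $E_f\otimes F_v\simeq E_v$ for all $v\in S$.
\end{prop}

\begin{proof}
Fix $v\in S$, and keep the components of $\varphi$ at the other places fixed. Since $g_v=1$, the number $\varphi_{C,1}(g)$ is the value at $\xi_v$ of a
$C(F_v)$-invariant functional. Likewise, $\varphi_f(\gamma g)$ is the value at $\gamma\xi_v$ of an $(N(F_v),\psi_f)$-functional. Now apply Lemma \ref{test}.
\end{proof}

\section{Fourier--Jacobi expansion along $J$}\label{FJ}

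\subsection{The non-archimedean case}
Let $\rho$ be an irreducible genuine admissible representation of $\Mp_2(k)$. Since $\omega$ is irreducible and admissible as a representation of $U$,
the product $\rho\otimes\omega$ is an irreducible admissible representation of $J$. It determines $\rho\simeq{\rm Hom}_U(\omega,\rho\otimes\omega)$.

\begin{lemma}\label{localFJ}
Let $V$ be a subquotient of $I_Q(\mu)$, with $\mu$ unramified and $z=\mu(\varpi)$.
\begin{enumerate}
\item Let $\rho$ be an irreducible unramified principal series with parameters $z'^{\pm1}$, where $q^{-1/4}\le|z'|\le q^{1/4}$.
If ${\rm Hom}_J(V,\rho\otimes\omega)\neq0$, then $q^{-1/4}\le|z|\le q^{1/4}$.
\item If ${\rm Hom}_J(V,\rho\otimes\omega)\neq0$ for two non-isomorphic even Weil representations $\rho$, then $z^2=q^{\pm1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $t=\beta^\vee(\varpi^2)$. By Lemma \ref{IQ}(2) and exactness, the eigenvalues of $t$ on $V_{f_0}$, counted with multiplicity, are among
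\begin{equation}\label{three}
q^{-3}z^2,\qquad q^{-3}z^{-2},\qquad q^{-2}.
\end{equation}
By \eqref{weil}, evaluation of Schwartz functions at $0$ gives a surjection from $(\rho\otimes\omega)_{f_0}$ onto the unnormalized Jacquet module $\rho_{X_\beta}$.
On this quotient, $t$ acts as $q^{-1}$ times its standard lift to $\Mp_2(k)$.

In case (1), $V$ surjects onto $\rho\otimes\omega$, and the lift of $t$ has the eigenvalues $q^{-2}z'^{\pm2}$ on $\rho_{X_\beta}$.
So $q^{-3}z'^2$ occurs in \eqref{three}. Since $|z'|^2<q$, we get $z'^2=z^{\pm2}$.

In case (2), $V$ surjects onto the direct sum of two non-isomorphic irreducible representations $\rho\otimes\omega$.
For each of them, $\rho_{X_\beta}$ is a line on which the lift of $t$ acts by $q^{-1}$. So $q^{-2}$ occurs at least twice in \eqref{three}.
\end{proof}

\subsection{The global case}
We call a finite place $v$ \emph{good} if $v\nmid6$ and $\pi_v$ is unramified.
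Since $\Xi(\pi)\ne\emptyset$, we have $\Xi(\pi_v)\neq\emptyset$, so Proposition \ref{unram} applies at every good place.

For $\phi\in\cS(\A)$, let $\theta_\phi(g)=\sum_{t\in F}(\omega(g)\phi)(t)$ be the associated theta function. For $\varphi\in\pi$, put
$$\FJ(\varphi,\phi)(h)=\int_{[U]}\varphi(uh)\overline{\theta_\phi(uh)}\,du,\qquad h\in\Mp_2(\A).$$
Let $\cF$ be the span of these genuine functions on $[\Mp_2]$. They are rapidly decreasing by \eqref{decay}, and in particular square-integrable.
Unfolding the theta function along $X_\alpha$ and using \eqref{weil}, we obtain for each $r\in F$
\begin{equation}\label{unfold}
\int_{F\bs\A}\FJ(\varphi,\phi)(x_\beta(b)h)\overline{\psi(rb)}\,db
=\int_\A\varphi_{f_r}(x_\alpha(t)h)\overline{(\omega(h)\phi)(t)}\,dt .
\end{equation}
Thus the $r$-th Fourier coefficient is non-zero on $\cF$ if and only if the $f_r$-th coefficient is non-zero on $\pi$ (cf.\ \cite[Section 2]{GuS}).
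For $r\ne0$, the algebra attached to $f_r$ is $F\times F[x]/(x^2+r)$.

\begin{prop}\label{globalFJ}
Assume that $\pi_v$ is a constituent of $I_Q(\mu_v)$, with $\mu_v$ unramified, at every good place $v$. Assume also that $\Xi(\pi)$ has at least two elements.
Then $z_v=\mu_v(\varpi_v)$ satisfies $q_v^{-1/4}\le|z_v|\le q_v^{1/4}$ for almost all $v$.
\end{prop}

\begin{proof}
We first show that $\cF$ is cuspidal. Fix a good place $v$ and $\varphi\in\pi$. By Lemma \ref{IQ}(2), the space $(\pi_v)_{f_0}$ is finite-dimensional,
and $\beta^\vee(\varpi_v)$ acts invertibly on it. Hence the sequence
$$n\longmapsto\varphi_{f_0}(\beta^\vee(\varpi_v^{-n})),\qquad n\in\Z,$$
is an exponential polynomial. By \eqref{decay}, it decreases faster than every exponential as $n\to+\infty$, so it is identically zero.
Thus $\varphi_{f_0}(1)=0$ for all $\varphi\in\pi$, and \eqref{unfold} with $r=0$ shows that $\cF$ lies in the space \eqref{wald}.

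Suppose that $\cF$ is not orthogonal to an irreducible cuspidal representation $\rho$. The Petersson product then gives a non-zero $J(F_v)$-invariant form on
$\pi_v\otimes\overline{\omega}_v\otimes\overline{\rho}_v$ for each finite $v$. By admissibility,
\begin{equation}\label{hom}
{\rm Hom}_{J(F_v)}(\pi_v,\rho_v\otimes\omega_v)\ne0 .
\end{equation}
If such a $\rho$ can be found in $\mathcal{A}_{00}$, the claim follows from \eqref{GJ} and Lemma \ref{localFJ}(1).

It remains to rule out that $\cF$ is orthogonal to $\mathcal{A}_{00}$. A cubic field is inert at infinitely many places, so $\Xi(\pi)$ contains no field, by Lemma \ref{IQ}(1).
Thus $\Xi(\pi)$ contains $E_{f_r}$ and $E_{f_{r'}}$ for some $r,r'\in F^\times$ with $r/r'$ not a square.
By \eqref{unfold}, the $r$-th coefficient does not vanish on $\cF$. It does vanish on the closed span of the spaces $\Theta_{r''}$ with $r''\notin rF^{\times2}$.
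Therefore $\cF$ is not orthogonal to some irreducible $\rho\subset\Theta_r$. In the same way, it is not orthogonal to some irreducible $\rho'\subset\Theta_{r'}$.

Choose a good place $v$ at which $r/r'$ is not a square and at which $\rho_v$ and $\rho'_v$ are even Weil representations.
They are not isomorphic, since they have different Whittaker characters. By \eqref{hom} and Lemma \ref{localFJ}(2), we have $z_v^2=q_v^{\pm1}$.
By Proposition \ref{unram}, $\Xi(\pi_v)$ has one element. But it contains the non-isomorphic algebras $E_{f_r}\otimes F_v$ and $E_{f_{r'}}\otimes F_v$, a contradiction.
\end{proof}

\section{Proofs of the main theorems}\label{proof}

\subsection{Proof of Theorem \ref{WA}}
A non-zero global coefficient gives a non-zero functional on each $\pi_v$, so the image is contained in the product.

Conversely, let $E_v\in\Xi(\pi_v)$ for $v\in S$, and take $\varphi\neq0$ as in Proposition \ref{global}.
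By weak approximation, $G(F)G(\A^S)$ is dense in $G(\A)$. Hence $\varphi(g)\ne0$ for some $g\in G(\A^S)$.
By \eqref{expansion} and Proposition \ref{global}, some $\varphi_f(\gamma g)$ with $f$ monic is non-zero, and $E_f$ has the required completions. \qed

\subsection{Proof of Theorem \ref{main}}
Two homomorphisms from a Galois group to $S_3$ with the same permutation character are conjugate. Indeed, they have the same kernel,
and every isomorphism between subgroups of $S_3$ is induced by conjugation.
By the Chebotarev density theorem, two non-isomorphic \'etale cubic algebras therefore have non-isomorphic completions on a set of places of positive density.

Suppose first that $\Xi(\pi)=\{E\}$. By Theorem \ref{WA}, $\Xi(\pi_v)=\{E\otimes F_v\}$ for every finite $v$.
At each good place, Proposition \ref{unram} gives $\pi_v=\sigma_{E\otimes F_v}$. This is \eqref{LI}, and we are in case (I).

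From now on, suppose that $\Xi(\pi)$ has at least two elements. Then the set
\begin{equation}\label{setP}
\cP=\{v\text{ good}\ |\ \#\Xi(\pi_v)\ge2\}
\end{equation}
has positive lower density. For $v\in\cP$, the representation $\pi_v$ is of type (a) or (b) in Proposition \ref{unram}.
Hence $\Xi(\pi_v)$ contains $F_v\times K_v$ for a ramified quadratic extension $K_v/F_v$.
By Theorem \ref{WA}, each $v\in\cP$ ramifies in some element of $\Xi(\pi)$. So $\Xi(\pi)$ is infinite.

\emph{Assume that $\Xi(\pi)$ contains no field.} By Theorem \ref{WA}, no $\Xi(\pi_v)$ contains a field.
By Proposition \ref{unram}, $\pi_v$ is a constituent of some $I_Q(\mu_v)$ at every good place. By \eqref{satQ},
$$L^S(s,\pi)=\zeta^S(s-1)\zeta^S(s)\zeta^S(s+1)D(s-\tfrac12)D(s+\tfrac12),$$
where $D(s)=\prod_{v\notin S}(1-z_vq_v^{-s})^{-1}(1-z_v^{-1}q_v^{-s})^{-1}$.
By Proposition \ref{globalFJ}, after enlarging $S$, the product $D(s)$ converges absolutely and does not vanish for ${\rm Re}(s)>\frac54$.
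Thus $L^S(s,\pi)$ has a pole at $s=2$, and Theorem \ref{GuS} gives \eqref{LI} or \eqref{LII}.
For almost all $v$, only one eigenvalue of $c_v$ has absolute value $q_v$, whereas \eqref{satE} has two such eigenvalues.
So \eqref{LII} holds, and we are in case (II).

\emph{Assume that $\Xi(\pi)$ contains a field.} Let $S$ and $(E_v)_{v\in S}\in\prod_{v\in S}\Xi(\pi_v)$ be given.
The field is inert at some finite place $v_0\notin S$, so $\Xi(\pi_{v_0})$ contains a field $E_{v_0}$.
We construct $E^{(1)},E^{(2)},\ldots$ in $\Xi(\pi)$ inductively.
Choose $v_i\in\cP$ outside $S\cup\{v_0\}$ and unramified in $E^{(1)},\ldots,E^{(i-1)}$.
By Theorem \ref{WA}, there is $E^{(i)}\in\Xi(\pi)$ with the completions $E_v$ for $v\in S\cup\{v_0\}$ and with the completion $F_{v_i}\times K_{v_i}$ at $v_i$.

The condition at $v_0$ makes $E^{(i)}$ a field. Inertia at $v_i$ acts through a transposition, so its Galois closure has group $S_3$.
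The intersection of this closure with the compositum of the previous ones is Galois over $F$ and unramified at $v_i$.
It equals $F$, because the conjugates of a transposition generate $S_3$.
Hence the compositum of the first $m$ closures has Galois group $S_3^m$. This proves the first assertion of (III).

The places which are inert in all or in none of $E^{(1)},\ldots,E^{(m)}$ have density $(\frac13)^m+(\frac23)^m$.
At every other good place, $\Xi(\pi_v)$ contains both a field and an algebra which is not a field, so $\pi_v$ is of type (a).
Letting $m\to\infty$ gives the second assertion of (III).

The three cases are clearly exclusive. Finally we prove the converse statements.
If \eqref{LI} holds, then $\pi_v=\sigma_{E\otimes F_v}$ for almost all $v$. By Proposition \ref{unip}, every element of $\Xi(\pi)$ has the same completions as $E$ almost everywhere,
so $\Xi(\pi)=\{E\}$. If \eqref{LII} holds, then $q_v$ is an eigenvalue of $c_v$ for almost all $v$, which excludes (III) by Proposition \ref{unram}.
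By \eqref{GJ} it is the only eigenvalue of absolute value $q_v$, which excludes (I). \qed

\subsection{Proof of Corollary \ref{RScor}}
By Proposition \ref{unram}, at a good place $q_v$ is an eigenvalue of $c_v$ if and only if $\Xi(\pi_v)$ contains no field.
Hence $d(\pi)=0$ in case (III) and $d(\pi)=1$ in case (II). In case (I), $d(\pi)$ is the density of the places at which $E\otimes F_v$ is not a field.
This is $\frac13$ if $E$ is a cyclic field, $\frac23$ if $E$ is a non-Galois field, and $1$ otherwise. In particular, (1) and (3) are equivalent.

Conditions (1) and (2) are equivalent by Theorem \ref{WA}, since every cubic field has an inert place.
Condition (1) holds exactly when we have \eqref{LII}, or \eqref{LI} with $E$ not a field. Both of these products have a pole at $s=2$.
The equivalence with (4) and (5) now follows from Theorem \ref{GuS}. \qed

\section{Counting the cubic algebras}\label{counting}

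In this section $F=\Q$, the character $\psi$ is the standard one, and we prove Theorem \ref{count}.
Let $p$ be a large prime in the set $\cP$ of \eqref{setP}. We say that a quantity is \emph{polynomially bounded} if it is $O_\pi(p^A)$ for an absolute constant $A$.
We will find $E\in\Xi(\pi)$ with polynomially bounded discriminant and
\begin{equation}\label{goal}
E\otimes\Q_p\simeq\Q_p\times\Q_p(\sqrt p),
\end{equation}
which is a field in case (III). Such a field is not Galois.
This is enough, because $\cP$ has positive lower density and at most $O(\log X)$ primes ramify in an algebra with $|\disc(E)|\le X$.

Let $\cK(m)\subset G(\widehat\Z)$ and $\Gamma(m)\subset G(\Z)$ be the principal congruence subgroups.

\subsection{The choice of a vector}
We apply the proof of Lemma \ref{test} to $\pi_p$ with $f^*=(1,0,-p,0)$.
Since $\pi_p$ is of type (a) or (b), Lemma \ref{bigcell} allows us to take $\xi_0$ Iwahori-fixed.
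By Hensel's lemma, every form congruent to $f^*$ modulo $p^3$ defines the algebra \eqref{goal}.
So we may take for $N_0$ the group generated by the $x_\gamma(p^{-3}\Z_p)\subset N(\Q_p)$.
Then $\xi_1$ is fixed by the principal congruence subgroup of level $p^{j}$, for an absolute constant $j$.
We take for $Q_0$ its intersection with $Q(\Q_p)$, and for $C_0$ the subgroup of $C(\Q_p)$ with coordinates in $p^{-j}\Z_p$.
The resulting adapted vector $\xi_p$ has level $p^{j'}$, with $j'$ absolute.

Fix, independently of $p$, a non-zero factorizable vector of $\pi$ which is finite under a maximal compact subgroup of $G(\R)$.
In case (III), choose it so that its component at one finite place $v_0$ is adapted to a field.
Let $\varphi$ be obtained by replacing its spherical component at $p$ by $\xi_p$, normalized so that $\sup|\varphi|=1$.
It is invariant under $\cK(m)$, where $m=m_0p^{j'}$ and $m_0$ is independent of $p$.

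The archimedean component of $\varphi$ is fixed by convolution with a function in $C_c^\infty(G(\R))$ which does not depend on $p$. Consequently,
\begin{equation}\label{deriv}
\sup|\mathcal{D}\varphi|=O_{\pi,\mathcal{D}}(1)
\end{equation}
for each left-invariant differential operator $\mathcal{D}$ on $G(\R)$.

\subsection{The choice of a point}
\begin{lemma}\label{point}
There is $g\in G(\R)$ with polynomially bounded entries such that $|\varphi(g)|>\frac12$.
\end{lemma}

\begin{proof}
By strong approximation and reduction theory, $|\varphi(\gamma_0h)|>\frac12$ for some $\gamma_0\in G(\Z)\subset G(\R)$ and some $h$ in a fixed Siegel set of $G(\R)$.
Only the class of $\gamma_0$ modulo $\Gamma(m)$ matters. Each element of $G(\Z/p^{j'}\Z)$ is a product of a bounded number of root elements,
and their parameters can be lifted to multiples of $m_0$ in $[0,m)$. So we may assume that $\gamma_0$ is polynomially bounded.

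Let $t$ be the torus component of $h$, so that $\alpha(t),\beta(t)\gg1$. The function $\varphi(\gamma_0\,\cdot\,)$ on $\Gamma(m)\bs G(\R)$ is cuspidal. Hence
$$\tfrac12<|\varphi(\gamma_0h)|\le\sup_n|\varphi(\gamma_0h)-\varphi(\gamma_0nh)|,$$
where $n$ runs over the elements of $N(\R)$ with coordinates in $[0,m]$.
The logarithm of $h^{-1}nh$ is $\beta(t)^{-1}$ times a polynomially bounded quantity. By \eqref{deriv}, $\beta(t)$ is polynomially bounded.
The same argument with $U$ in place of $N$ bounds $\alpha(t)$. Thus $g=\gamma_0h$ is as required.
\end{proof}

\subsection{Truncation of the Fourier expansion}
We use an elementary estimate. Consider a smooth function on $(\R/m\Z)^i$, $i\le4$, whose derivatives of order at most five are bounded by $Y$.
Then the sum of the absolute values of its Fourier coefficients at the frequencies $\mathbf{n}/m$ with $|\mathbf{n}|>H$ is $O(Ym^5/H)$.

Apply this to $c\mapsto\varphi(cg)$ on $C(\R)$, with $g$ as in Lemma \ref{point}. Its derivatives are polynomially bounded by \eqref{deriv}.
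We obtain a character $\chi$ of $[C]$ of polynomially bounded height such that $|\varphi_{C,\chi}(g)|^{-1}$ is polynomially bounded.
By Proposition \ref{global}, $\chi\neq1$. Write $\chi=\chi_1^\gamma$, with $\gamma\in L(\Q)$ of polynomially bounded height.

Now consider $n\mapsto\varphi_{C,\chi_1}(n\gamma g)$ on $N(\R)/Z(\R)\simeq\R^4$, where $\gamma$ is embedded diagonally in $G(\A)$.
It is periodic under $m'\Z^4$ for a polynomially bounded integer $m'$, and its derivatives of order at most five are polynomially bounded.
Its value at the identity is $\varphi_{C,\chi}(g)$.
By the same estimate and \eqref{expansion}, $\varphi_f(\gamma g)\neq0$ for a monic form $f$ of polynomially bounded height.

By Proposition \ref{global}, the algebra $E_f\in\Xi(\pi)$ satisfies \eqref{goal}, and it is a field in case (III).
Its discriminant is polynomially bounded, since the height of $f$ is. This proves Theorem \ref{count}. \qed

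\section{Quaternionic modular forms}\label{quat}

Let $F=\Q$, and let $\pi_l$ be the quaternionic discrete series of $G(\R)$ of weight $l$. Its infinitesimal character is
$$\nu_l=(5\alpha+3\beta)+(l-2)(3\alpha+2\beta).$$
A cuspidal modular form of weight $l$ is a $G(\R)$-equivariant map from $\pi_l$ to the space of cusp forms on $G(\A)$ (see \cite[Sections 6 and 7]{GGS} and \cite{Po}).

\begin{proof}[Proof of Corollary \ref{QMF}]
Suppose that a non-zero form has no non-zero coefficient attached to a cubic field. The same then holds for the closed $G(\A)$-invariant subspace which it generates.
This subspace contains an irreducible $\pi$, and $\pi_\infty\simeq\pi_l$.
By Corollary \ref{RScor} and Theorem \ref{GuS}, $\pi$ has a non-zero period over $H=\SU_3^K$ for some $K$. Hence $\pi_l$ embeds in $C^\infty(H(\R)\bs G(\R))$.

Let $\mathcal{Z}$ be the element of the center of the enveloping algebra which acts in infinitesimal character $\nu$ by
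$$\prod_{\gamma>0,\ \gamma\ {\rm long}}\big(\langle\nu,\gamma^\vee\rangle^2-1\big).$$
The variety $H(\C)\bs G(\C)$ is a smooth affine quadric of dimension six. Its coordinate ring is the sum of the irreducible representations with highest weights $n(2\alpha+\beta)$, $n\ge0$.
By \eqref{table}, their infinitesimal characters satisfy $\langle\nu,\beta^\vee\rangle=1$.
Thus $\mathcal{Z}$ induces the zero differential operator on $H\bs G$, and it annihilates $\pi_l$.

On the other hand, the pairings of $\nu_l$ with the coroots of the positive long roots are $l-1$, $l$ and $2l-1$.
None of them equals $\pm1$ when $l\ge3$. This is a contradiction.
\end{proof}

\begin{thebibliography}{HMS}

\bibitem[BZ]{BZ} I. N. Bernstein and A. V. Zelevinsky, \emph{Representations of the group $GL(n,F)$, where $F$ is a non-archimedean local field}, Russian Math. Surveys \textbf{31} (1976), no. 3, 1--68.

\bibitem[Ga]{Ga} W. T. Gan, \emph{Multiplicity formula for cubic unipotent Arthur packets}, Duke Math. J. \textbf{130} (2005), 297--320.

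\bibitem[GGS]{GGS} W. T. Gan, B. Gross and G. Savin, \emph{Fourier coefficients of modular forms on $G_2$}, Duke Math. J. \textbf{115} (2002), 105--169.

\bibitem[GG]{GG} W. T. Gan and N. Gurevich, \emph{Nontempered A-packets of $G_2$: liftings from $\widetilde{SL}_2$}, Amer. J. Math. \textbf{128} (2006), 1105--1185.

\bibitem[GGJ]{GGJ} W. T. Gan, N. Gurevich and D. Jiang, \emph{Cubic unipotent Arthur parameters and multiplicities of square integrable automorphic forms}, Invent. Math. \textbf{149} (2002), 225--265.

\bibitem[GaS]{GaS} W. T. Gan and G. Savin, \emph{Howe duality and dichotomy for exceptional theta correspondences}, Invent. Math. \textbf{232} (2023); arXiv:2102.00372.

\bibitem[GJ]{GJ} S. Gelbart and H. Jacquet, \emph{A relation between automorphic representations of $GL(2)$ and $GL(3)$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{11} (1978), 471--542.

\bibitem[GPS]{GPS} S. Gelbart and I. Piatetski-Shapiro, \emph{Distinguished representations and modular forms of half-integral weight}, Invent. Math. \textbf{59} (1980), 145--188.

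\bibitem[GuS]{GuS} N. Gurevich and A. Segal, \emph{Poles of the standard $L$-function of $G_2$ and the Rallis--Schiffmann lift}, Canad. J. Math. \textbf{71} (2019); arXiv:1606.09069.

\bibitem[Ho]{Ho} R. Howe, \emph{Automorphic forms of low rank}, Lecture Notes in Math. \textbf{880}, Springer, 1981, 211--248.

\bibitem[HMS]{HMS} J.-S. Huang, K. Magaard and G. Savin, \emph{Unipotent representations of $G_2$ arising from the minimal representation of $D_4^E$}, J. Reine Angew. Math. \textbf{500} (1998), 65--81.

\bibitem[Ik]{Ik} T. Ikeda, \emph{On the theory of Jacobi forms and Fourier--Jacobi coefficients of Eisenstein series}, J. Math. Kyoto Univ. \textbf{34} (1994), 615--636.

\bibitem[KY]{KY} H. H. Kim and T. Yamauchi, \emph{On the Fourier expansion of Gan--Gurevich lifts on the exceptional group of type $G_2$}, arXiv:2411.16953.

\bibitem[Li]{Li} J.-S. Li, \emph{Distinguished cusp forms are theta series}, Duke Math. J. \textbf{59} (1989), 175--189.

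\bibitem[Mu]{Mu} G. Mui\'c, \emph{The unitary dual of $p$-adic $G_2$}, Duke Math. J. \textbf{90} (1997), 465--493.

\bibitem[Po]{Po} A. Pollack, \emph{Modular forms on $G_2$ and their standard $L$-function}, arXiv:1807.03884.

\bibitem[RS]{RS} S. Rallis and G. Schiffmann, \emph{Theta correspondence associated to $G_2$}, Amer. J. Math. \textbf{111} (1989), 801--849.

\bibitem[Vi]{Vi} M.-F. Vign\'eras, \emph{Facteurs gamma et \'equations fonctionnelles}, Lecture Notes in Math. \textbf{627}, Springer, 1977, 79--103.

\bibitem[Wa1]{Wa1} J.-L. Waldspurger, \emph{Correspondance de Shimura}, J. Math. Pures Appl. \textbf{59} (1980), 1--132.

\bibitem[Wa2]{Wa2} J.-L. Waldspurger, \emph{Correspondances de Shimura et quaternions}, Forum Math. \textbf{3} (1991), 219--307.

\end{thebibliography}

\end{document}
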